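\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.6cm]{geometry}

\newcommand{\kk}{\Bbbk}
\newcommand{\RR}{\mathbb R}\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}\newcommand{\cV}{\mathcal V}
\newcommand{\bA}{\mathbf A}\newcommand{\bB}{\mathbf B}
\newcommand{\Db}{\mathbf D^{\mathrm b}}\newcommand{\Dqc}{\mathbf D_{\mathrm{qc}}}
\newcommand{\eps}{\epsilon}\newcommand{\sn}{\mathsf n}
\DeclareMathOperator{\Sh}{Sh}\DeclareMathOperator{\MS}{SS}
\DeclareMathOperator{\ms}{ss}\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\df}{def}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\im}{Im}

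\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Atomic decompositions for toric $G$-fibrations]{Atomic decompositions for derived categories of toric $G$-fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Elagin, Schneider and Shinder proved Kontsevich's conjecture on canonical semi-orthogonal decompositions in dimension at most two. We extend their atomic theory to a class of varieties of unbounded dimension. It contains all smooth projective toric varieties, and all fibrations with toric fibres over a variety with nef canonical class or over a surface of non-negative Kodaira dimension. The decompositions are well-defined up to mutation and compatible with every rational derived contraction, birational or not. The result holds for any group action and over any perfect field. We avoid Sarkisov links and obtain the decompositions from a Hamiltonian flow acting on sheaves on a real torus.
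\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A morphism $f\colon X\to X'$ of smooth projective varieties with $\mathrm Rf_*\cO_X=\cO_{X'}$ makes $\Db(X')$ a semi-orthogonal component of $\Db(X)$. A variety can have many such morphisms. Do the resulting components all come from one decomposition of $\Db(X)$?

\begin{conjecture}[Kontsevich]\label{conj}
Every smooth projective variety has a preferred mutation class of semi-orthogonal decompositions, and these classes respect geometric operations such as blow-ups and fibrations.
\end{conjecture}

See \cite{HL} for a formulation through stability conditions and \cite{KKPY} for the Hodge-theoretic counterpart. Elagin, Schneider and Shinder \cite{ESS} axiomatised the conjecture in the notion of a \emph{$G$-atomic theory} (Definition~\ref{def:AT}). Their main theorem \cite[Theorem 1.3]{ESS} provides such a theory for $G$-varieties of dimension at most two. Its proof runs through the list of Sarkisov links. As they point out, in higher dimension there is no such list and the minimal model program leaves the class of smooth varieties. Moreover, from dimension three on, full exceptional collections can fall into infinitely many mutation classes \cite{Nor,OY}, so the choice of class is a real issue.

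In this paper we extend the theory of \cite{ESS} to varieties of arbitrary dimension that are fibred in toric varieties.

\subsection{Atomic decompositions for toric $G$-fibrations}

Let $\kk$ be an algebraically closed field and $G$ a group, whose action need not be $\kk$-linear.

\begin{definition}\label{def:fib}
A \emph{toric fibration} is a smooth projective variety $X$ admitting an \'etale locally trivial fibration $X\to B$ whose fibre is a toric variety, where either $K_B$ is nef or $B$ is a surface of non-negative Kodaira dimension. The base and the fibre are both allowed to be a point.

Let $\cV_G$ be the category whose objects are the $G$-varieties that have dimension at most two or are toric fibrations, and whose morphisms are all equivariant rational derived contractions.
\end{definition}

\begin{theorem}[see Theorems \ref{thm:toric} and \ref{thm:main}]\label{thm:intro}
For every group $G$, the atomic theory of \cite{ESS} extends to a $G$-atomic theory for $\cV_G$. These theories are compatible with passing to subgroups. Every atom of a toric $G$-variety is generated by an orthogonal exceptional collection that $G$ permutes transitively.
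\end{theorem}

No torus action or fibration is part of the data. Toric varieties are not assumed Fano, and the theorem covers every morphism $f$ between them with $f_*\cO=\cO$, whether or not it factors into smooth blow-ups and bundles.

\begin{example}
The permutohedral variety $X$ of dimension $n$ resolves the standard Cremona involution of $\PP^n$. For $G=S_{n+1}$, a single mutation class of $G$-invariant decompositions of $\Db(X)$ contains the pull-back of an atomic decomposition of $\PP^n$ under either of the two projections. The same class contains a refinement of a decomposition invariant under $S_{n+1}\times\ZZ/2$, although this group preserves neither projection.
\end{example}

The closest earlier results are the following. Kawamata \cite{Kaw} constructed full exceptional collections on toric varieties from runs of the minimal model program. Invariant collections were found in many cases in \cite{BDM}, and for toric Fano varieties in \cite{Fan}. The content of Theorem~\ref{thm:intro} lies in selecting one mutation class on each variety so that all equivariant contractions respect the selection.

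The guiding idea comes from mirror symmetry: components should correspond to critical values of a Laurent polynomial $W$. It was related to the toric minimal model program in \cite{BDFKK} and to toric birational maps, at the level of quantum cohomology, in \cite{Ir}. It was carried to constructible sheaves for Fano varieties in \cite{FZ}. Ideas from toric mirror symmetry were used in \cite{GQSX} to show that the cohomology of a toric variety is a permutation representation.

Our proof has four steps. The coherent-constructible correspondence identifies $\Dqc(X)$, for $X$ toric, with a category $\cC$ of sheaves on a real torus $T$. In Section~\ref{sec:flows} we show that a suitable gradient-like Hamiltonian $q$ on $T^*T$ decomposes $\cC$, with one component for each critical value. The tools are Tamarkin's extra variable \cite{Tam}, the quantisation theorem of \cite{GKS}, and a nearby cycle construction in the spirit of \cite{NS}. In Section~\ref{sec:LG} we take $q=\im W$ and show that varying $W$ changes the decomposition by mutations. Next we show that the decomposition of the target of a contraction is carried by a cluster of critical points of $W$. This is the main point, and its proof occupies Appendix~\ref{app}. Finally, in Section~\ref{sec:AT} we pass to fibrations and compare with \cite{ESS}.

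\subsection{The arithmetic case}

Galois descent gives the following.

\begin{theorem}[see \S\ref{ss:perfect}]\label{thm:perfect}
Let $\kk$ be a perfect field and $H$ a group. There is an $H$-atomic theory for the varieties over $\kk$ with $\kk$-linear $H$-action that have dimension at most two or become toric fibrations over $\bar\kk$, and for rational derived contractions between them. It extends the theory of \cite{ESS} and is compatible with subgroups and algebraic field extensions.
\end{theorem}

In particular an arithmetic toric variety has a well-defined multiset of atoms $\Db(L,\mathbf a)$, with $L/\kk$ finite and $\mathbf a\in\mathrm{Br}(L)$. This multiset contains the atoms of each of its smooth contractions.

We do not prove Conjecture~\ref{conj} in general, even for threefolds. The blow-up of a toric variety along an arbitrary centre usually leaves $\cV_G$, so our atoms do not yet obstruct rationality. Remark~\ref{rem:proper} shows that any solution in dimension three has to use projectivity.

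\section{Preliminaries}

Except in \S\ref{ss:perfect}, $\kk$ is algebraically closed. Its prime field is $\kk_0$. Varieties are smooth, projective and irreducible.

\subsection{Atomic theories}

A \emph{$G$-variety} is a variety on which $G$ acts by scheme automorphisms, with finite orbits on $N_1$. A \emph{rational derived contraction} is a morphism $f$ with $\mathrm Rf_*\cO=\cO$ whose generic fibre is smooth and geometrically rational. In dimension at most two these are the notions of \cite{ESS}. We write SOD for semi-orthogonal decomposition, and we discard zero components.

\begin{definition}[{\cite[\S4.1]{ESS}}]\label{def:AT}
A \emph{$G$-atomic theory} for a category $\cV$ of $G$-varieties and derived contractions assigns to each $X$ a set of $G$-invariant SODs of $\Db(X)$, called atomic, such that:
\begin{enumerate}[label=(A\arabic*)]
\item the atomic SODs of $X$ form one orbit under mutations;
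\item for each $f\colon X\to X'$ in $\cV$ there are atomic SODs $\langle\bB_1,\dots,\bB_r\rangle$ of $\Db(X')$ and $\langle\bA_1,\dots,\bA_m,f^*\bB_1,\dots,f^*\bB_r\rangle$ of $\Db(X)$.
\end{enumerate}
Theories for $G$ and $H\subset G$ are \emph{compatible} if on each $X$ some $H$-atomic SOD refines some $G$-atomic SOD.
\end{definition}

\begin{remark}\label{rem:subseq}
For (A2) it is enough that $f^*\bB_1,\dots,f^*\bB_r$ occur, in this order, among the components of an atomic SOD. Indeed, the other components can be mutated to the left through them.
\end{remark}

\subsection{Toric varieties}\label{ss:toric}

Let $N$, $M$ be dual lattices of rank $n$, and let $X=X_\Sigma$ be the variety of a smooth projective fan in $N_\RR$. We use two standard facts \cite{Dem,Cox}.

First, $\Aut_\kk(X)=\Aut^0(X)\cdot\Aut(\Sigma)$, the group $\Aut^0(X)$ is the kernel of the action on $\Pic X$, and any two toric structures on $X$ are conjugate under $\Aut^0(X)$. Exceptional objects are rigid, so $\Aut^0(X)$ fixes them.

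Second, a morphism $f\colon X\to X'$ with $f_*\cO=\cO$ is determined by a face of the nef cone. It is induced by a surjection $\pi\colon N\to N'$ that maps each cone of $\Sigma$ into a cone of a fan $\Sigma'$ with $X'=X_{\Sigma'}$, and it is a rational derived contraction. Every primitive ray generator $b$ of $\Sigma'$ is the image of a ray generator of $\Sigma$. To see this, lift $b$ to $N$ and expand the lift in the generators of a cone containing it.

\subsection{Microsupports}

For a manifold $P$, let $\Sh(P)$ be the unbounded derived $\infty$-category of sheaves of $\kk_0$-vector spaces. We use the microsupport $\MS$ and the estimates of \cite[Chapter V]{KS} for proper direct images and non-characteristic operations; see \cite{RS} for unbounded complexes. If $\Omega\subset T^*P$ is closed and conic, the category $\Sh_\Omega(P)$ of sheaves with microsupport in $\Omega$ is closed under limits and colimits \cite{GV}.

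\begin{definition}
A \emph{homotopy} in $\Sh_\Omega(P)$ is a sheaf $\cF$ on $P\times I$, for an open interval $I$, such that every $(\omega,s^*)\in\MS(\cF)$ satisfies $\omega\in\Omega$ and $|s^*|\le C|\omega|$. Here $s^*$ is the component along $I$, and $C$ is locally bounded on $I$. The slices $\cF_s$ and the direct images $\cF_{[a,b]}$ to $P$ of $\cF|_{P\times[a,b]}$ then lie in $\Sh_\Omega(P)$.

A \emph{homotopy functor} on $\Sh_\Omega(P)$ is a functor that preserves limits and colimits and inverts all restriction maps $\cF_{[a,b]}\to\cF_s$, $s\in[a,b]$.
\end{definition}

\begin{theorem}[{\cite[Theorem 3.7, Remark 3.9]{GKS}}]\label{thm:GKS}
Let $H$ be a possibly time-dependent smooth function on the complement of the zero section in $T^*P$, homogeneous of degree one and with complete flow $\phi_s$. There are autoequivalences $\Phi_s$ of $\Sh(P)$, given by properly supported kernels, with $\Phi_0=\mathrm{id}$, that move microsupports by $\phi_s$ away from the zero section. The $\Phi_sF$ are the slices of a sheaf on $P\times\RR$ on whose microsupport $|s^*|=|H|$. The construction works in smooth families of functions $H$.
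\end{theorem}

We apply this with $P=T$ or $T\times\RR$ for a compact torus $T$, and with $H$ invariant under translations of $\RR$. Then $\Phi_sF$ is a homotopy in $s$ and in any further parameter. Each $\Phi_s$ takes homotopies to homotopies and commutes with $\cF\mapsto\cF_{[a,b]}$.

\subsection{The coherent-constructible correspondence}

A \emph{marked fan} $(\Sigma,A)$ is a complete simplicial fan together with a set $A\subset N$ consisting of one non-zero vector on each ray. A smooth fan is marked by its primitive generators unless we say otherwise. For $a\in A$ let $\chi_a\ge0$ be the function on $N_\RR$ that is linear on cones and satisfies $\chi_a(b)=\delta_{ab}$ for $b\in A$.

Put $T=M_\RR/2\pi M$. Write $(\theta,\xi)$ for points of $T^*T=T\times N_\RR$, and $\theta_v=\langle\theta,v\rangle$ for $v\in N$. Define
\[
h=\sum_a\chi_a(\xi),\quad h_\pm=\sum_a\chi_a(\xi)(1\pm\cos\theta_a),\quad
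\Lambda=\{h_-=0\},\quad \Omega_\delta=\{h_-\le\delta h_+\},
\]
and let $\cC=\Sh_\Lambda(T)$.

The following theorem goes back to Bondal and is due to \cite{FLTZ,Tr,Kuw}. We use the version of \cite[Theorem C]{BH}, which allows arbitrary coefficients, composed with $\theta\mapsto-2\pi\theta$.

\begin{theorem}
For a smooth projective fan there is a symmetric monoidal equivalence $\kappa\colon\Dqc(X_{\Sigma,\kk_0})\to\cC$, where $\cC$ carries the convolution product. It sends an ample line bundle with polytope $\Delta$ to the $!$-direct image of the dualising sheaf of the interior of $-2\pi\Delta$.
\end{theorem}

Let $(\Sigma,A)$ be a marked fan, $\Sigma'$ a smooth projective fan, and $\pi\colon N\to N'$ a surjection mapping cones into cones. Objects attached to $\Sigma'$ carry a prime, and $i\colon T'\hookrightarrow T$ is dual to $\pi$. For $\theta\in T'$ we have $\theta_a=\sum_b\chi'_b(\pi a)\theta_b$ with non-negative integer coefficients. Also $\chi'_b(\pi\xi)=\sum_a\chi_a(\xi)\chi'_b(\pi a)$. Hence
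\begin{equation}\label{eq:hh}
h_-(\theta,\xi)\le C\,h'_-(\theta,\pi\xi),\qquad h'(\pi\xi)\le C\,h(\xi)\qquad(\theta\in T').
\end{equation}
Since $\MS(i_*F)=\{(\theta,\xi):\theta\in T',\ (\theta,\pi\xi)\in\MS(F)\}$, the functor $i_*$ embeds $\cC'$ into $\cC$.

\begin{lemma}\label{lem:pull}
Suppose that $\Sigma$ is also smooth and projective, and let $f$ be the morphism induced by $\pi$. For every exceptional perfect complex $\mathcal E$ on $X_{\Sigma',\kk_0}$, the objects $\kappa^{-1}i_*\kappa'(\mathcal E)$ and $f^*\mathcal E$ become isomorphic over $\kk$.
\end{lemma}

\begin{proof}
The functor $\kappa^{-1}i_*\kappa'$ is symmetric monoidal and preserves colimits. By Tannaka duality \cite[Theorem 1.5]{Bh} it equals $g^*$ for a morphism $g$. It is fully faithful, so $g_*\cO=\cO$. Convolution of dualising sheaves of relatively open polytopes corresponds to Minkowski sum. Thus $g^*L'\otimes L\cong f^*L'\otimes L$ for all ample $L$ and $L'$. So $g$ differs from $f$ by an automorphism of $X_{\Sigma'}$ that is trivial on $\Pic$, and such an automorphism fixes $\mathcal E$.
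\end{proof}

\section{Semi-orthogonal decompositions from Hamiltonian flows}\label{sec:flows}

In this section $(\Sigma,A)$ is any marked fan.

\subsection{Hyperbolic Hamiltonians}

The flow of a function $q$ on $T^*T$ is given by $\dot\theta=-\partial_\xi q$, $\dot\xi=\partial_\theta q$. Let $\partial_a$ be the derivative in $\xi$ in the direction $a$. The \emph{defect} of $q$ is the function
\[
\df(q)=C_0\Big(\big|q-\sum_a\chi_a\sin\theta_a\big|+\big|\partial_\theta q-\sum_a\chi_a\cos\theta_a\,a\big|+\sum_a\chi_a\,|\partial_aq-\sin\theta_a|\Big).
\]
It is convex in $q$. For small $s$ the vector $\xi+s\sum\chi_a\cos\theta_a\,a$ stays in the cone of $\xi$, and the $\chi_a$ are Lipschitz. So along a trajectory we have, almost everywhere,
\[
\dot\chi_a=\chi_a\cos\theta_a+O(\df(q)/C_0),\qquad \chi_a\dot\theta_a=-\chi_a\sin\theta_a+O(\df(q)/C_0).
\]
We fix $C_0$ so large that this implies
\begin{equation}\label{eq:hyp}
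|\dot h_+-h_+|\le\df(q),\qquad|\dot h_-+h_-|\le\df(q).
\end{equation}

\begin{definition}
Let $0<\eps\le1/10$. A smooth function $q$ on $T^*T$ is \emph{$\eps$-hyperbolic} if it is homogeneous of degree one in $\xi$ outside a compact set and $\df(q)\le\eps\max(1,h)$ on $\{h\ge\eps\}$. \emph{Hyperbolic} means $1/10$-hyperbolic.
\end{definition}

Put $\varrho=h_-/\max(1,h_+)$ and
\[
K=\{h_+\le1,\ h_-\le1\},\qquad E=\Omega_1\cap\{h_+\ge1\},\qquad\text{so that } K\cup E=\{\varrho\le1\}.
\]

\begin{lemma}\label{lem:dyn}
Let $q$ be $\eps$-hyperbolic. Its forward flow preserves $K\cup E$ and takes it into $\{\varrho\le4\eps\}$ after a bounded time. It preserves $E$, where $h_+$ grows exponentially. Critical points of $q$ in $\{h\le2\}$ satisfy $h\le2\eps$.
\end{lemma}

\begin{proof}
On $\{\varrho\le2,\ h\ge\eps\}$ we have $\df(q)\le2\eps\max(1,h_+)$. By \eqref{eq:hyp}, on $\{\varrho\le 2\}$ we get $\dot h_+\ge h_+/2$ if $h_+\ge1/2$, and $\dot h_-\le-h_-/2$ if $\varrho\ge4\eps$. So $\dot\varrho\le-\varrho/2$ whenever $4\eps\le\varrho\le2$. At a critical point \eqref{eq:hyp} gives $h\le\df(q)$.
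\end{proof}

\begin{lemma}\label{lem:model}
For each $\eps>0$ there is a smooth homogeneous function $q_\eps$ on $\{\xi\ne0\}$ with $\df(q_\eps)\le\eps h$. It has the form $\sum_a\psi_a(\xi)\sin\theta_a$, where $\psi_a\ge0$ vanishes near $\{\chi_a=0\}$. Any function of this form vanishes on $\Lambda$, and its forward flow preserves $\Lambda$.
\end{lemma}

\begin{proof}
Take $\lambda$ small. Let $\psi_a(\xi)$ be the average of $\max(0,\chi_a-\lambda h)(g\xi)$ against a smooth probability density on $\mathrm{GL}(N_\RR)$ supported within $\lambda^2$ of the identity. Then $\psi_a=\chi_a+O(\lambda h)$, the differential $d\psi_a$ is bounded, and $\partial_b\psi_a=\delta_{ab}+O(\lambda)$ where $\chi_b\ge2\lambda h$. So the defect is $O(\lambda h)$.

At a point of $\Lambda$ the flow is $\dot\theta=0$, $\dot\xi=\sum\psi_aa$. This vector lies in the smallest cone containing $\xi$.
\end{proof}

\subsection{Retraction onto $\cC$}

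\begin{proposition}\label{prop:rho}
There is a homotopy functor $\rho\colon\Sh_{\Omega_1}(T)\to\cC$ with $\rho|_\cC\cong\mathrm{id}$. For $0<\delta\le1$, every homotopy functor $\Theta$ on $\Sh_{\Omega_\delta}(T)$ satisfies $\Theta\cong\Theta\circ\rho$.
\end{proposition}

\begin{proof}
Fix $\delta$. Take a time-dependent convex combination of the $q_\eps$, with $\eps\le\delta/10$ and $\eps\to0$ as $s\to\infty$. Reparametrise time so that the flow is stationary for $s\le0$. By \eqref{eq:hyp}, as in Lemma~\ref{lem:dyn}, the flow takes $\Omega_\delta$ into $\Omega_{\delta(s)}$, where $\delta(s)\le\delta$ decreases to $0$. Let $\Psi_s$ be its quantisation. For $F\in\Sh_{\Omega_\delta}(T)$ let $\cF$ be the homotopy $(\Psi_sF)$, and put
\[
\cF_{[s,\infty)}=\lim_b\cF_{[s,b]},\qquad\rho_\delta F=\operatorname*{colim}_s\cF_{[s,\infty)}.
\]
The microsupport of $\rho_\delta F$ lies in $\bigcap\Omega_{\delta(s)}=\Lambda$. Every homotopy functor inverts the natural maps $F\leftarrow\cF_{[0,\infty)}\to\rho_\delta F$. If $F\in\cC$, then $s^*=0$ on $\MS(\cF)$ by Lemma~\ref{lem:model}. In that case $\cF$ is constant in $s$ and the two maps are isomorphisms.

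The set $\Lambda$ lies in the conormal bundles of finitely many translated subtori. So every point of $T$ is the centre of arbitrarily small balls $U$ such that the conormal bundle of $\partial U$ meets $\Lambda$ only in the zero section. For large $s$ the same holds for $\Omega_{\delta(s)}$. On $\Sh_{\Omega_{\delta(s)}}(T)$ we then have $\Gamma(U,-)\cong\Gamma(\overline U,-)$. This is a homotopy functor: the first form preserves limits, the second preserves colimits, and along a homotopy it gives a sheaf on $I$ with microsupport in the zero section. Therefore
\begin{equation}\label{eq:test}
\Gamma(U,\rho_\delta F)\cong\Gamma(U,\Psi_sF),
\end{equation}
and the right side is a homotopy functor of $F$. The functors $\Gamma(U,-)$ on $\cC$ preserve limits and colimits and jointly detect isomorphisms. So $\rho_\delta$ is a homotopy functor. Put $\rho=\rho_1$. On $\Sh_{\Omega_\delta}(T)$ we have $\rho\cong\rho\rho_\delta\cong\rho_\delta$, which completes the proof.
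\end{proof}

These properties determine $\rho$ up to isomorphism.

\subsection{The decomposition}

Let $(t,\tau)$ be the coordinates on $T^*\RR$.

\begin{definition}
A \emph{representative} is a sheaf $\cG$ on $T\times\RR$ with
\[
\MS(\cG)\subset\{\tau\ge0,\ h_-\le\max(\tau,h_+)\}
\]
that vanishes for $t\ll0$ and is the pull-back of a sheaf $\cG_\infty$ on $T$ for $t\gg0$. It \emph{represents} $[\cG]=\rho(\cG_\infty)\in\cC$. Let $\ms(\cG)\subset K\cup E$ be the closed set of those $(\theta,\xi)$ for which some $(\theta,t;\xi,1)$ lies in $\MS(\cG)$. A number $t_0$ is \emph{regular} for $\cG$ if all such points with $t$ near $t_0$ have $(\theta,\xi)\in E$.
\end{definition}

Over an interval of regular values $\tau\le h_+$ on $\MS(\cG)$, so there $\cG$ is a homotopy in $\Sh_{\Omega_1}(T)$. Since $\tau\ge0$, the maps $\cG_{[a,b]}\to\cG_b$ are always isomorphisms. This gives natural maps $\cG_\infty\to\cG_t$. For $F\in\Sh_{\Omega_1}(T)$ the sheaf $\tilde F=F\boxtimes(\kk_0)_{[0,\infty)}$ represents $\rho F$.

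A hyperbolic $q$ is \emph{gradient-like} if it has finitely many critical points in $K$ and some smooth function $p$ satisfies $\dot p>0$ on the rest of $K$. From now on, critical points are always taken in $K$. The value of $q$ at a critical point is its \emph{level}. A point is \emph{trapped} if its forward trajectory stays in $K$; the trajectory then converges to a critical point. Let $\spec\cG$ be the set of values of $q$ at the trapped points of $\ms(\cG)$. It is a set of levels.

The function $|\tau|\,q(\theta,\xi/|\tau|)$ extends smoothly to the complement of the zero section in $T^*(T\times\RR)$. Let $\Phi_s$ be its quantisation. On $\{\tau=1\}$ its flow is the flow of $q$ together with
\begin{equation}\label{eq:t}
\dot t=-q+\langle\partial_\xi q,\xi\rangle .
\end{equation}
On $\{\tau=0\}$ it is the flow of the homogeneous part of $q$, and $\dot t$ is bounded everywhere. By Lemma~\ref{lem:dyn}, $\Phi_s$ preserves representatives for $s\ge0$. The slices of $\Phi_s\cG$ at $t\gg0$ form a homotopy in $s$, so $[\Phi_s\cG]\cong[\cG]$ naturally.

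\begin{lemma}\label{lem:long}
Let $q$ be gradient-like, $\cG$ a representative, $\delta>0$, and $U$ a neighbourhood of the critical points with level in $\spec\cG$. For $s\gg0$, if $(\theta,t;\xi,1)\in\MS(\Phi_s\cG)$ and $(\theta,\xi)\notin E$, then $(\theta,\xi)$ is the end of a trajectory in $K$ starting in $U$, and $|t/s+q(\theta,\xi)|<\delta$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:dyn}, the point is the end of a trajectory of duration $s$ that starts in $\ms(\cG)$ and lies in $K$. Since $p$ is bounded on $K$, such a trajectory spends a bounded time outside any given neighbourhood of the critical set. So the last term of \eqref{eq:t} integrates to $o(s)$, and the trajectory passes close to a critical point. As $s\to\infty$, the starting points accumulate only at trapped points of $\ms(\cG)$. Since $q$ is conserved, the level of that critical point lies in $\spec\cG$.
\end{proof}

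Thus if $J\subset\RR$ is closed and disjoint from $\spec\cG$, the numbers $-cs$ with $c\in J$ are regular for $\Phi_s\cG$ once $s$ is large. If $J$ contains no level, the bound on $s$ depends on $\cG$ only through the range of $t$ on $\MS(\cG)\cap\{\tau>0\}$. It is also uniform in compact families of pairs $(p,q)$.

\begin{theorem}\label{thm:SOD}
A gradient-like $\eps$-hyperbolic $q$ with levels $\mu_1>\dots>\mu_m$ defines an SOD
\[
\cC=\langle\cC_{\mu_1},\dots,\cC_{\mu_m}\rangle
\]
into possibly zero subcategories closed under direct sums. It has the following properties.
\begin{enumerate}[label=(\alph*)]
\item If $\mu\notin\spec\cG$, then the component of $[\cG]$ in $\cC_\mu$ is zero.
\item Let $U$ be a neighbourhood of the critical points of level $\mu$. Every object of $\cC_\mu$ has a representative $\cG$ with $\MS(\cG)\subset\{h_-\le4\eps\max(\tau,h_+)\}$ such that each point of $\ms(\cG)\setminus E$ is the end of a trajectory in $K$ starting in $U$.
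\item The SOD is constant along a smooth path of such pairs $(p,q)$, if the $q$ are homogeneous outside a common compact set and the set of levels is constant. In particular it depends only on $q|_K$.
\end{enumerate}
\end{theorem}

\begin{proof}
Fix a number $c$ that is not a level.

\emph{Step 1: the functor $\Pi_c$.} For $s\gg0$ consider the arrow
\begin{equation}\label{eq:arrow}
[\cG]\cong\rho\big((\Phi_s\cG)_\infty\big)\longrightarrow\rho\big((\Phi_s\cG)_{-cs}\big).
\end{equation}
Near the line $t=-cs$, the family $(\Phi_s\cG)$ has $|s^*|+\tau\le C|\xi|$ on its microsupport. So its restriction to this line is a homotopy, and \eqref{eq:arrow} does not depend on $s$. Taking $\cG=\tilde F$ gives a functor $\Pi_c\colon\cC\to\cC$ and a transformation $j\colon\mathrm{id}\to\Pi_c$.

We claim that for every $\cG$ the arrow \eqref{eq:arrow} is isomorphic to $j_{[\cG]}$. The arrow is unchanged along a homotopy of representatives with bounded range of $t$, because such a homotopy induces homotopies of both slices. The sheaves $\cG\otimes(\kk_0)_{\{t\ge\lambda\}}$ form a homotopy of this kind. Indeed, their total microsupport consists of covectors $(\xi,\tau+\tau')$ with $(\xi,\tau)\in\MS(\cG)$ and $\tau'\ge0$, and with $\lambda$-component $-\tau'$. Followed by a translation, this homotopy joins $\cG$ to $\widetilde{\cG_\infty}$.

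Next, the arrow \eqref{eq:arrow} for $\tilde F$ is a homotopy functor of $F\in\Sh_{\Omega_1}(T)$. It preserves limits because $\tilde F$ is a direct image from $T\times(0,\infty)$, and because a non-characteristic restriction agrees with a shift of the $!$-restriction. By Proposition~\ref{prop:rho} we may replace $\cG_\infty$ by $\rho(\cG_\infty)$. This proves the claim.

\emph{Step 2: semi-orthogonality.} Let $\cC_{<c}=\ker\Pi_c$, and let $\cC_{>c}$ consist of the objects on which $j$ is invertible. Both are triangulated and closed under sums. Naturality of $j$ gives $\Hom(\cC_{<c},\cC_{>c})=0$.

If $\spec\cG\subset(-\infty,c)$, then all $t\le-cs$ are regular for $\Phi_s\cG$, so $[\cG]\in\cC_{<c}$. If $\spec\cG\subset(c,\infty)$, then all $t\ge-cs$ are regular, so $[\cG]\in\cC_{>c}$.

\emph{Step 3: truncation.} Let $\cG$ be a representative with an interval $[t_0-\delta,t_0+\delta]$ of regular values. Choose a smooth function $g$ with $0\le g'\le1$, equal to $t$ for $t\le t_0-\delta$ and to $t_0$ for $t\ge t_0+\delta$. The maps $\cG_t\xleftarrow{\sim}\cG_{[g(t),t]}\to\cG_{g(t)}$, taken in the family over $t$, define a morphism $\cG\to g^*\cG$. Let $\cG'$ be its fibre.

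The pull-back by $g$ is non-characteristic and replaces $(\xi,\tau)$ by $(\xi,g'\tau)$. Also $E$ is stable under dilations by factors $\ge1$. So $g^*\cG$ and $\cG'$ are representatives. Outside $E$, the set $\ms(g^*\cG)$ comes from the part of $\MS(\cG)$ over $t<t_0$, and $\ms(\cG')$ comes from the part over $t>t_0$.

Apply this to $\Phi_s\tilde F$ and $t_0=-cs$. By Lemma~\ref{lem:long}, $\spec g^*\cG\subset(c,\infty)$ and $\spec\cG'\subset(-\infty,c)$. Hence $\cC=\langle\cC_{>c},\cC_{<c}\rangle$, and $\Pi_c$ is the projection to $\cC_{>c}$. Every object of $\cC_{<c}$ now has a representative with spectrum below $c$. So $\cC_{<c}$ increases with $c$ and changes only at levels. For $c<\mu<c'$ close to a level $\mu$, put $\cC_\mu=\cC_{>c}\cap\cC_{<c'}$. This gives the SOD.

\emph{Step 4: the properties.} In (a), the interval $[-c's,-cs]$ is regular for $\Phi_s\cG$. So $\Pi_c[\cG]\cong\Pi_{c'}[\cG]$ lies in $\cC_{>c'}$, as required.

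For (b), let $F\in\cC_\mu$ and truncate $\Phi_s\tilde F$ at $-cs$ and at $-c's$. The middle part represents $F$ and has spectrum in $\{\mu\}$. Apply $\Phi_{s'}$ with $s'\gg0$ to it, and use Lemmas~\ref{lem:dyn} and~\ref{lem:long}.

In (c), one value of $s$ serves the whole path, and both slices in \eqref{eq:arrow} form homotopies in the path parameter. The last assertion follows by linear interpolation, since the defect is convex.
\end{proof}

\section{Landau--Ginzburg potentials}\label{sec:LG}

\subsection{Admissible potentials}

Let $(\Sigma,A)$ be a marked fan and $A^+\supset A$ a finite subset of $N\setminus0$. Put $\chi_v=0$ for $v\in A^+\setminus A$. Let $Y=M_\CC/2\pi iM$, with coordinate $\zeta=u+i\theta$. A \emph{weight} $\ell\in\RR^{A^+}$ defines
\[
z_v=e^{\langle\zeta,v\rangle-\ell_v},\qquad r_v=|z_v|,\qquad\varphi(u)=\sum_{v\in A^+}r_v,\qquad\xi=d\varphi=\sum_vr_vv .
\]
The map $u\mapsto\xi$ is a diffeomorphism, and we use it to identify $Y$ with $T^*T$. The Hessian $Q=\sum r_v\,v\otimes v$ defines a K\"ahler metric on $Y$. By the Cauchy--Riemann equations, the flow of $\im W$ for a holomorphic function $W$ is the gradient flow of $\re W$.

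A weight $\ell$ is \emph{nef} if $\langle\ell,r-\chi(\xi)\rangle\ge0$ for all $r\in\RR_{\ge0}^{A^+}$, where $\xi=\sum r_vv$. It is \emph{ample} if moreover equality forces $r=\chi(\xi)$. For $A^+=A$ these are the usual notions for toric divisors. Fix an ample weight $\ell^*$. We say that $\ell$ has \emph{depth} at least $\nu$ if $\ell-\nu\ell^*$ is nef.

\begin{lemma}\label{lem:deep}
On $\{h\le3\}$ we have $\langle\ell,r-\chi(\xi)\rangle\le C$ and $|d_\xi r_v|\le C$, with $C$ independent of $\ell$. If $\ell$ has depth at least $\nu$, then on this set
\[
r_v=\chi_v+O(1/\nu),\qquad\chi_b\,\partial_br_v=\chi_b\delta_{bv}+O(1/\nu)\qquad(b\in A,\ v\in A^+).
\]
\end{lemma}

\begin{proof}
Since $\sum(r_v-\chi_v)v=0$, we have $\langle\ell,r-\chi\rangle=\sum(\chi_v-r_v)\log r_v$. This is bounded above when $0\le\chi_v\le3$. The map $r\mapsto r-\chi$ is piecewise linear, so $|r-\chi|\le C\langle\ell^*,r-\chi\rangle=O(1/\nu)$.

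Next, $d_\xi r_v=r_vQ^{-1}v$. By the Cauchy--Binet formula this equals
\[
\frac1{\det Q}\sum_Jr_vr_J\det(J,v)\det(J,-),\qquad r_J=\prod_{w\in J}r_w,
\]
where $J$ runs over the $(n-1)$-element subsets of $A^+$. The same formula gives $\det Q\ge r_vr_J$ whenever $\det(J,v)\ne0$. So $d_\xi r_v$ is bounded.

Finally, let $\sigma$ be a maximal cone containing $\xi$. If $b\notin\sigma$ then $\chi_b=0$. Otherwise take $m\in M_\RR$ with $\langle m,a\rangle=\delta_{ab}$ for $a\in A\cap\sigma$. Then $Qm=\chi_bb+O(1/\nu)$, and so $\chi_b\partial_br_v=r_v\langle m,v\rangle+O(1/\nu)=\chi_b\delta_{bv}+O(1/\nu)$.
\end{proof}

A \emph{potential} is a weight together with a function
\[
W=\sum_{a\in A}z_a+\sum_{v\in A^+\setminus A}c_vz_v+R(z),
\]
where $c_v\in\CC$ and $R$ is a bounded holomorphic function on the polydisc $\{|z_v|<5\}$. Write $\|R\|$ for its supremum norm. If $\ell$ has large depth $\nu$, then Lemma~\ref{lem:deep} and the Cauchy estimates give
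\begin{equation}\label{eq:def}
\df(\im W)\le C\big(\|R\|+(1+|c|)/\nu\big)\quad\text{on }\{h\le3\}.
\end{equation}

Glue $\im W$ to a function $q_\eps$ from Lemma~\ref{lem:model}, using a fixed cut-off function of $\xi$ that varies only in $\{2<h<3\}$. If $\df(\im W)\le\eps$ on $\{h\le3\}$, the result $q$ is $C\eps$-hyperbolic. Fix $\eps_0$ with $C\eps_0\le1/10$. We call $W$ \emph{admissible} if $r_v<4$ and $\df(\im W)<\eps_0$ on $\{h\le3\}$.

In this case the critical set of $W$ is a compact analytic subset of the interior of $K$, hence finite. So $q$ is gradient-like with $p=\re W$, and Theorem~\ref{thm:SOD} gives an SOD of $\cC$ that depends only on $W$. In a connected family of admissible potentials the number of critical points, counted with multiplicity, is constant.

\subsection{Wall-crossing}

\begin{lemma}\label{lem:stab}
Let $W_\lambda$ be a smooth family of admissible potentials. Let $S$ be a set of critical points of $W_0$ such that, if $y\in S$ and $y'$ is critical with $W_0(y')-W_0(y)\in\RR_{>0}$, then $y'\in S$. Let $S_\lambda$ be the set of critical points of $W_\lambda$ near $S$. Consider those $\lambda$ near $0$ for which no point of $S_\lambda$ shares its level with a critical point outside $S_\lambda$. Then the subcategory generated by the components of $W_\lambda$ at the levels of $S_\lambda$ is the same for all these $\lambda$.
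\end{lemma}

\begin{proof}
Let $\lambda,\lambda'$ be two such parameters. Take an object of a component of $W_\lambda$ at a level of $S_\lambda$, with a representative $\cG$ as in Theorem~\ref{thm:SOD}(b). A point of $\ms(\cG)$ that is trapped for $W_{\lambda'}$ gives a path in $K$. The path starts near some $y\in S$, follows the flow of $W_\lambda$ and then that of $W_{\lambda'}$, and ends near a critical point $y'$ of $W_0$.

Along the path $\im W_0$ is constant and $\re W_0$ increases, up to errors that tend to $0$ with $\lambda$ and $\lambda'$. So $W_0(y')-W_0(y)\in\RR_{\ge0}$. If the difference is positive, then $y'\in S$. If it is zero, then $y'=y$, because crossing a fixed small shell around $y$ raises the real part by a fixed amount. Theorem~\ref{thm:SOD}(a) now gives one inclusion, and the other follows by symmetry.
\end{proof}

Let a finite group $\Gamma$ act on $(N,\Sigma,A,A^+)$. An admissible potential with $\Gamma$-invariant $\ell$, $c$ and $R$ is \emph{$\Gamma$-Morse} if its critical points are non-degenerate and $W$ separates their $\Gamma$-orbits. It is \emph{$\Gamma$-generic} if moreover $\im W$ separates the orbits. The components are then indexed by the orbits. For the trivial group we say Morse and generic.

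\begin{corollary}\label{cor:mut}
Consider a connected family of $\Gamma$-Morse potentials in which the $\Gamma$-generic ones are dense.
\begin{enumerate}
\item The equivalence class of the component attached to an orbit of critical points is preserved by continuation of the orbit.
\item Suppose that $\Sigma$ is smooth and projective, and that the components are generated by exceptional collections of perfect complexes. Then the induced SODs of $\Db(X_\Sigma)$ are mutation-equivalent.
\end{enumerate}
\end{corollary}

\begin{proof}
It is enough to compare the $\Gamma$-generic members near one member $W_0$. Let $S_1,S_2,\dots$ be the orbits of one level of $W_0$, ordered by decreasing $\re W_0$. For a nearby $\Gamma$-generic member their components are consecutive, in some order. By Lemma~\ref{lem:stab}, the category $\mathcal D_k$ generated by the components of $S_1,\dots,S_k$ does not depend on the member. The component of $S_k$ is equivalent to $\mathcal D_k/\mathcal D_{k-1}$, which proves (1).

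For (2), mutate the component of $S_k$ to the left of those of $S_1,\dots,S_{k-1}$, starting with the largest $k$. The resulting components $\mathcal D_k\cap\mathcal D_{k-1}^\perp$ do not depend on the member.
\end{proof}

\subsection{Standard potentials and pull-backs}

Let $\Sigma$ be smooth and projective, and let $A^+=A$. Fix an $\Aut(\Sigma)$-invariant $\ell^*$, a lower bound on the depth of $\ell$, and a strict upper bound on $\|R\|$, so that \eqref{eq:def} guarantees admissibility. Potentials within these bounds are called \emph{standard}.

\begin{lemma}\label{lem:conn}
The $\Gamma$-generic potentials are dense among the invariant standard potentials of any given invariant weight. Any two $\Gamma$-generic standard potentials lie in a family as in Corollary~\ref{cor:mut}.
\end{lemma}

\begin{proof}
Let $R$ vary in a finite-dimensional space of invariant functions that contains the given ones and all invariant polynomials up to a large degree. The $z_a$ generate the algebra $\CC[N]$. So by interpolation and averaging we can prescribe any invariant system of $2$-jets on the critical set.

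Suppose that $y$ is a degenerate critical point. Choose an invariant polynomial $P$ that is critical at $y$ and whose Hessian there is the complexification of a $\Gamma$-invariant scalar product on $M_\RR$. For small $\lambda\ne0$, the point $y$ is a non-degenerate critical point of $W+\lambda P$. By conservation of multiplicity, the number of distinct critical points has grown. After finitely many such steps all critical points are non-degenerate. The critical values of different orbits can then be moved independently. This proves density.

For a fixed weight, the $\Gamma$-Morse locus is obtained from a convex open set by twice removing a proper analytic subset. So it is connected and non-empty. The $\Gamma$-Morse condition is open and the weights form a convex set, so the whole locus is connected.
\end{proof}

The next statement is the source of axiom (A2). Its proof is long and is given in Appendix~\ref{app}.

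\begin{proposition}\label{prop:key}
Let $(\Sigma,A)$ be a marked fan and $A^+\supset A$ a set with an ample weight. Let $\Sigma'$ be a smooth projective fan, and let $\pi\colon N\to N'$ be a surjection that maps cones into cones and satisfies $A'\subset\pi(A^+)$. Let a finite group $\Gamma$ act on these data. Then there is an invariant potential
\[
W^\circ=e^{-i\alpha}\sum_{v\in A^+}z_v,
\]
with $\alpha$ arbitrarily small and with a weight of arbitrarily large depth, that has the following property. For each $\Gamma$-generic $W$ of the same weight and sufficiently close to $W^\circ$, there are a $\Gamma$-generic standard potential $W'$ for $\Sigma'$ and a strictly increasing map $\mu\mapsto\mu^\dagger$ from the levels of $W'$ to those of $W$ such that $i_*\cC'_\mu\subset\cC_{\mu^\dagger}$.
\end{proposition}

\subsection{The components are exceptional}

\begin{proposition}\label{prop:exc}
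Let $\Sigma'$ be smooth and projective. Each non-zero component of a generic standard potential for $\Sigma'$ is generated by one exceptional perfect complex.
\end{proposition}

\begin{proof}
We first pass to a marking for which monodromy is transitive on the critical points. Let $\phi$ be an integral strictly convex support function of $\Sigma'$, positive away from $0$. Take $\Sigma=\Sigma'$ and $A=\{mb/\phi(b):b\in A'\}$, with $m$ large and divisible, and put $A^+=A\cup A'$. Then $h=\phi/m$ is strictly convex and $h<1$ on $A'$. So the weight $\ell^*=(1,\dots,1)$ is ample. For $c\in\CC^{A'}$ and small $\alpha$ consider
\[
W_c=e^{-i\alpha}\Big(\sum_{a\in A}z_a+\sum_{b\in A'}c_bz_b\Big).
\]

\emph{Step 1: all components of generic $W_c$ are equivalent.} Replacing $\ell$ by $\ell+\nu\ell^*$ multiplies $W_c$ and $\xi$ by $e^{-\nu}$. For $c$ in a compact set and all large $\nu$, the potential is admissible by \eqref{eq:def}, and $K$ exhausts $Y$ as $\nu$ grows. No critical point crosses $\partial K$, so all critical points of $W_c$ on $Y$ lie in $K$.

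Thus $\{(c,\zeta):dW_c(\zeta)=0\}$ is finite over $\CC^{A'}$. It is irreducible, being an affine bundle over $Y$. The derivative of a critical value with respect to $c_b$ is $e^{-i\alpha}z_b(\zeta)$, and the $z_b$ separate the points of $Y$. So differences of critical values are non-constant. Hence $W_c$ is Morse on a dense Zariski open set, and generic on a dense subset of it. Over this open set the critical points form a connected covering. Corollary~\ref{cor:mut}(1), with parameters $(c,\alpha,\nu)$, proves the claim.

\emph{Step 2: they are zero or equivalent to $\mathbf D(\kk_0)$.} Take $\alpha=0$ and $c=(1,\dots,1)$. The point $\theta=\xi=0$ is a non-degenerate critical point. On $\{\theta=0,\ h\le 2\}$ the flow is $\dot\theta=0$, $\dot\xi=\xi$. So this fibre is the unstable manifold, and its non-constant trajectories enter the interior of $E$.

Let $U_0\ni0$ be a ball in $T$ on which all $\cos\theta_a$ are positive, so that $T^*U_0\subset\Omega_1$. For a nearby generic $c$, trajectories starting close to the continued critical point stay over $U_0$ until they enter $E$. By Theorem~\ref{thm:SOD}(b), each object of the corresponding component has a representative $\cG$ with $\ms(\cG)\subset E\cup T^*U_0$.

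Let $U$ be a ball as in \eqref{eq:test}, with $\delta=1$ and $0\notin\overline U$. Put $P=\Psi_s^{-1}(\kk_0)_U$, so that $\mathrm R\!\Hom(P,F)\cong\Gamma(U,\rho F)$. The set $\MS(P)$ meets $\Omega_1$ only in the zero section, so $P$ is constant on $U_0$. Taking for $F$ the skyscraper sheaf at $0$ shows that $P|_{U_0}=0$. Hence $\MS(P)\cap\ms(\cG)=\emptyset$.

It follows that the direct image to $\RR$ of $\mathcal Hom(P\boxtimes\kk_0,\cG)$ has microsupport in the zero section. It vanishes for $t\ll0$, so $\Gamma(U,[\cG])=\mathrm R\!\Hom(P,\cG_\infty)=0$. Thus the component consists of sheaves supported at $0$. Being closed under sums, it is zero or $\mathbf D(\kk_0)$.

\emph{Step 3: return to $\Sigma'$.} Apply Proposition~\ref{prop:key} with $\pi=\mathrm{id}$ and $W=W_c$. It gives a generic standard potential whose components embed, compatibly with sums, into those of $W_c$. So they too are zero or $\mathbf D(\kk_0)$. By Lemma~\ref{lem:conn} and Corollary~\ref{cor:mut}(1), the same holds for every generic standard potential.

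The right orthogonal of the last non-zero component is closed under sums. So the generator $\mathcal E$ of this component is compact, that is, an exceptional perfect complex. The category $\mathcal E^\perp$ is generated by perfect complexes, so its compact objects are perfect. We conclude by induction on the number of components.
\end{proof}

\section{Atomic theories}\label{sec:AT}

\subsection{Atomic theory for toric varieties}

\begin{proposition}\label{prop:class}
Let a finite group $\Gamma$ act on a smooth projective fan $\Sigma$. The $\Gamma$-generic standard potentials define a single mutation class $\cA(\Sigma,\Gamma)$ of SODs of $\Db(X_\Sigma)$. Each component is generated by an orthogonal exceptional collection, defined over $\kk_0$ and permuted transitively by $\Gamma$. Moreover:
\begin{enumerate}
\item for $\Gamma_1\subset\Gamma$, splitting these collections into $\Gamma_1$-orbits gives a member of $\cA(\Sigma,\Gamma_1)$;
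\item \textup{(A2)} holds for the morphism $f\colon X_\Sigma\to X_{\Sigma'}$ induced by any equivariant surjection $\pi$ that maps cones into cones of a smooth projective fan $\Sigma'$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $W$ be $\Gamma$-generic, and perturb it to generic potentials by small polynomials. Let $y$ be a critical point. By Lemma~\ref{lem:stab} with $S=\{y\}$, the component $\cC_y$ attached to $y$ does not depend on the perturbation. Hence $\gamma\cC_y=\cC_{\gamma y}$ for $\gamma\in\Gamma$. By the same lemma with $S=\Gamma y$, the $\cC_{\gamma y}$ generate the component of $W$. The perturbed levels of the points of $\Gamma y$ can be put in any order, so the categories attached to distinct points of $\Gamma y$ are mutually orthogonal.

The description of the components now follows from Proposition~\ref{prop:exc} and from Lemma~\ref{lem:pull} applied to automorphisms of the fan. The exceptional objects generate $\Dqc$, so they form a full collection. We extend scalars to $\kk$.

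By Lemma~\ref{lem:conn} and Corollary~\ref{cor:mut}(2), these SODs lie in one mutation class. The class does not depend on the bounds defining standard potentials, because any two choices have $\Gamma$-generic potentials in common. A small $\Gamma_1$-generic perturbation of $W$ proves (1).

For (2), we have $A'\subset\pi(A)$ by \S\ref{ss:toric}, so Proposition~\ref{prop:key} applies with $A^+=A$. By Lemma~\ref{lem:pull}, the pull-back of each component of $W'$ lies in a component of $W$, and the order is preserved. A non-zero invariant thick subcategory of a component is the whole component, by transitivity. Now use Remark~\ref{rem:subseq}.
\end{proof}

\begin{theorem}\label{thm:toric}
For every $G$ there is a $G$-atomic theory for toric $G$-varieties and all equivariant morphisms $f$ with $f_*\cO=\cO$. These theories are compatible with subgroups. Each atom is generated by a $G$-transitive orthogonal exceptional collection.
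\end{theorem}

\begin{proof}
Write $X=X_\Sigma$. Let $\Gamma$ consist of the elements of $\Aut(\Sigma)$ that act on $\Pic X$ as some element of $G$ does. Each $g\in G$ is a product of an automorphism of $\kk$, an element of $\Aut^0(X)$ and an element of $\Gamma$. The first two factors fix every exceptional object defined over $\kk_0$. So $G$ and $\Gamma$ have the same orbits on such objects. We declare $\cA(\Sigma,\Gamma)$ to be the atomic class. By \S\ref{ss:toric} it does not depend on the toric structure. Compatibility with subgroups is Proposition~\ref{prop:class}(1).

An equivariant $f\colon X\to X'$ corresponds to a $\Gamma$-invariant face of the nef cone. So $\Gamma$ acts on the fan $\Sigma'$ of $X'$, and its image in $\mathrm{GL}(\Pic X')$ is that of $G$. By Proposition~\ref{prop:class}(1), $\cA(\Sigma',\Gamma)$ is then the atomic class of $X'$. Axiom (A2) is Proposition~\ref{prop:class}(2).
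\end{proof}

\subsection{Atomic theory for toric fibrations}

\begin{lemma}\label{lem:maps}
Let $X\to B$ be as in Definition~\ref{def:fib}, and let $f\colon X\to X'$ be a rational derived contraction onto a toric fibration or onto a variety of dimension at most two. Then $X'$ is a toric fibration. For any fibration $X'\to B'$ as in Definition~\ref{def:fib}, $f$ covers a birational morphism $B\to B'$. The map $X\to X'\times_{B'}B$ is, \'etale locally on $B$, the product of the identity with a contraction of toric varieties.
\end{lemma}

\begin{proof}
A base as in Definition~\ref{def:fib} carries no non-constant free rational curve. General free curves map to free curves under separable dominant maps. General fibres of a rational derived contraction are connected by free curves. Hence any separable dominant map from the source of a rational derived contraction to such a base factors rationally through the target.

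Suppose that $X'\to B'$ is given. By this principle, $X\to B'$ factors through a map $B\dashrightarrow B'$, which is a morphism by the rigidity lemma. Likewise $X\to B$ factors through $X'$ and then through $B'$. So $B\to B'$ is birational. A contraction of $X$ over $B$ is defined by a line bundle, and \'etale locally on $B$ a line bundle is pulled back from the toric fibre. This gives the last assertion.

Now let $\dim X'\le2$. The map $X\to B$ factors through $X'\dashrightarrow B$. If $B$ is a point, then $X'$ is toric. If $\dim B=\dim X'$, then $X'$ is birational to $B$ and is itself a base. Otherwise $B$ is a curve of positive genus and $f$ is a contraction over $B$, so $X'\to B$ is a $\PP^1$-bundle.
\end{proof}

In particular the fibration $X\to B$ is unique, hence equivariant, and the morphisms of $\cV_G$ are closed under composition.

\begin{proposition}\label{prop:fib}
The theories of Theorem~\ref{thm:toric} extend to toric fibrations, compatibly with subgroups.
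\end{proposition}

\begin{proof}
\emph{Step 1: the relative decomposition.} Let $X_\Sigma$ be the fibre and $\Pi=\Aut_\kk(X_\Sigma)/\Aut^0(X_\Sigma)$. The isomorphisms $X_b\cong X_\Sigma$, modulo $\Aut^0(X_\Sigma)$, form a $\Pi$-torsor over $B$ with a commuting action of $G$. Choose a $G$-orbit of its connected components, and let $\Gamma\subset\Aut(\Sigma)$ be the preimage of the stabiliser of this orbit in $\Pi$. Another choice conjugates all the data.

A member $\langle\bB_1,\dots,\bB_m\rangle$ of $\cA(\Sigma,\Gamma)$ now transports to every closed fibre. Let $\bA_k\subset\Db(X)$ consist of the objects whose restrictions to all closed fibres lie in $\bB_k$. \'Etale locally on $B$, these categories form the product SOD. Since SODs linear over the base satisfy descent \cite{AE,BOR}, we get a $G$-invariant SOD $\Db(X)=\langle\bA_1,\dots,\bA_m\rangle$. This construction commutes with mutations and with base change.

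The exceptional generators of $\bB_k$ on the fibres are parametrised by a finite \'etale $G$-cover $B_k\to B$. Families of these objects form a $\mathbb G_m$-gerbe $\alpha_k$ on $B_k$, and the universal family gives $\bA_k\cong\Db(B_k,\alpha_k)$. If $K_B$ is nef, we declare $\langle\bA_1,\dots,\bA_m\rangle$ atomic.

\emph{Step 2: non-minimal surfaces.} Let $B$ be a surface of non-negative Kodaira dimension. Let $B_k\to B_k^{\min}$ be the morphism to the minimal model, factored into blow-ups of $G$-orbits. A \emph{normalisation} is a choice of an $\alpha_k$-twisted line bundle on each irreducible exceptional curve $C\cong\PP^1$. For each $C$ the choices form a $\ZZ$-torsor.

The Brauer group is a birational invariant, and the lattice of exceptional curves is unimodular. So a normalisation determines an identification of $\alpha_k$ with a pull-back from $B_k^{\min}$ in which the chosen bundles have degree zero. It is unique up to line bundles on $B_k^{\min}$. Orlov's blow-up formula is linear over $B_k^{\min}$, so it holds for twisted sheaves. It splits $\bA_k$ into $\Db(B_k^{\min},\alpha_k)$ and one orthogonal exceptional collection for each blown-up orbit. The order of the blow-ups affects only the order of orthogonal components.

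A $G$-invariant normalisation exists. To see this, view a twisted line bundle on $C$ as a family $\mathcal E$ of exceptional objects on $X_C=X\times_BC$. The stabiliser $G_C$ preserves an ample class on $X_C$, so a subgroup of finite index acts trivially on $\Pic X_C$. Line bundles on a fibre extend to $X_C$ and generate $K_0$ of the fibre. So for some $L\in\Pic X_C$, the Euler characteristic of $\mathcal E\otimes L$ is injective on the $\ZZ$-torsor. The subgroup therefore acts trivially on the torsor. So does $G_C$, since it acts by translations.

Two invariant normalisations differ by an invariant exceptional divisor. Such a divisor is an integral combination of the canonical classes of the intermediate surfaces. Twisting by the canonical bundle of an intermediate surface preserves the components of later blow-ups. On the twisted derived category of that surface it acts as a shift of the Serre functor. So it is realised by mutations.

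We declare the refined SOD atomic. Mutation functors of the relative SOD identify the corresponding covers and gerbes equivariantly, so they respect the refinements. Thus the mutation class is well defined.

\emph{Step 3: the axioms.} By Lemma~\ref{lem:maps}, a morphism is the composition of a contraction over $B$ and a base change along $B\to B'$. For a contraction over $B$, Proposition~\ref{prop:class}(2) shows that the components of a relative SOD of the target pull back to a subsequence of the $\bA_k$. The covers and gerbes are the same, and we take the same normalisations.

The morphism $B\to B'$ is an isomorphism or a composition of blow-ups of orbits on a surface. It does not change the fundamental group, hence not $\Gamma$. We use the normalisations given by pulling back from $B'_k$. In both cases the atoms of the target pull back to a subsequence of the atoms of the source, and Remark~\ref{rem:subseq} gives (A2).

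Passing to a subgroup shrinks $\Gamma$ and splits the covers $B_k$ and the blown-up orbits into smaller orbits. By Proposition~\ref{prop:class}(1), this refines the SOD up to reordering orthogonal components.
\end{proof}

\subsection{Comparison with the theory for surfaces}

\begin{theorem}\label{thm:main}
The theories of Proposition~\ref{prop:fib} and of \cite[Theorem 1.3]{ESS} agree on toric fibrations of dimension at most two. Together they form a $G$-atomic theory for $\cV_G$, compatible with subgroups.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:maps}, every morphism of $\cV_G$ lies in the domain of one of the two theories. So it is enough to prove the first statement. For points, curves and surfaces of non-negative Kodaira dimension the constructions coincide. For a $\PP^1$-bundle over a curve of positive genus both SODs have two components, and (A2) determines them.

For toric surfaces, (A2) reduces us to the $G$-minimal case, because the kernel of the blow-up of one orbit has no non-trivial invariant SOD. A toric conic bundle has at most two singular fibres. So by \cite[\S2.2]{ESS}, a $G$-minimal toric surface is a Hirzebruch surface with an invariant ruling, or a del Pezzo surface of degree $9$, $8$ or $6$ with invariant Picard rank one.

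For a ruling, both theories split the kernel, which is equivalent to $\Db(\PP^1)$, into two exceptional objects. Any two such splittings are mutation-equivalent.

In the del Pezzo case $K_0(X)^G$ has rank three, so our SOD consists of three orthogonal blocks. By Karpov and Nogin \cite{KN}, on these three surfaces a full three-block collection is unique up to mutations, twists by line bundles and the Weyl group; see \cite{AB} for arbitrary characteristic. The three-block SOD $\mathcal S$ used in \cite{ESS} is invariant under the Weyl group and has $\langle\cO\rangle$ as a component. So our SOD mutates to $L\otimes\mathcal S$ for a line bundle $L$, and $L$ must be $G$-invariant.

The group $(\Pic X)^G$ is generated by $\cO(1)$, $\cO(1,1)$ or $\omega_X$ respectively. In the first two cases, mutating the first block of $\mathcal S$ to the end gives its twist by the generator, after one further mutation on the quadric. The twist by $\omega_X$ is a composition of mutations by Serre duality.
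\end{proof}

\subsection{Non-closed fields}\label{ss:perfect}

\begin{proof}[Proof of Theorem~\ref{thm:perfect}]
Put $G=H\times\mathrm{Gal}(\bar\kk/\kk)$. By \cite[\S4.4]{ESS}, a $G$-atomic theory over $\bar\kk$ descends to an $H$-atomic theory for the varieties and morphisms whose scalar extensions lie in its domain. Apply this to Theorem~\ref{thm:main}. Passing to a subgroup of $H$ or to an algebraic extension of $\kk$ amounts to passing to a subgroup of $G$.
\end{proof}

\begin{remark}\label{rem:proper}
Projectivity entered through the ample weight, and it cannot be dropped from Conjecture~\ref{conj}. There is no atomic theory for smooth proper three-dimensional algebraic spaces over $\CC$, even for trivial $G$ and smooth blow-ups.

To see this, let $C$ be a smooth curve of bidegree $(3,3)$ on a smooth quadric in $\PP^3$, invariant under a linear involution $\iota$ that exchanges the rulings. Let $X$ be the blow-up of $C$; this is the classical resolution of a nodal cubic threefold. SODs are rigid \cite{BOR}, so those of $\Db(\PP^3)$ are $\mathrm{PGL}_4$-invariant. The category $\Db(C)$ is indecomposable \cite{Ok}. By (A1) and (A2), every component of every atomic SOD of $X$ would be $\iota$-invariant.

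The strict transform of the quadric has normal bundle $\cO(-1,-1)$. So it can be blown down along one ruling to a smooth algebraic space. The kernel of this contraction is not $\iota$-invariant, which contradicts (A2).
\end{remark}

\appendix

\section{Proof of Proposition~\ref{prop:key}}\label{app}

\subsection*{Coordinates}

Fix an invariant weight $\ell^0$ of large depth and an invariant strictly convex support function $\phi$ of $\Sigma'$. The weight $(\phi(\pi v))_v$ is nef. We use the weights
\[
\ell_v=\ell^0_v+\nu\,\phi(\pi v),\qquad\nu\to\infty .
\]

Choose an invariant splitting $M_\RR=V\oplus M'_\RR$ and write $u=u_0+u'$. The subspace $\ker\pi_\RR$ is a union of cones of $\Sigma$. So $\varphi_0=\sum_{\pi v=0}r_v$ is a proper strictly convex function of $u_0$, independent of $\nu$. Adding a linear function to $\ell^0$ only translates $u$. We may therefore assume that $\varphi_0$ attains its minimum $w_0$ at $u_0=0$. Its Hessian there defines a quadratic form $x^2$ and a Hermitian norm $|x|$ on $V_\CC$.

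Let $\eta>0$ be small. On the covering $V_\CC\times Y'\to Y$ write $\zeta=\sqrt\eta\,x+\zeta'$, and put
\[
z'_b=\eta^{-1}m_b\,e^{\langle\zeta',b\rangle-\nu\phi(b)},\quad m_b=\sum_{\pi v=b}e^{-\ell^0_v}>0,\quad r'_b=|z'_b|,\quad\sn=|x|^2+\sum_{b\in A'}r'_b .
\]
The $z'_b$ are the monomials of an invariant weight for $\Sigma'$ whose depth tends to infinity with $\nu$. Since $\Sigma'$ is smooth, the exponents in
\[
z_v=e^{-\ell^0_v}\,e^{\sqrt\eta\langle x,v\rangle}\prod_b(\eta z'_b/m_b)^{\chi'_b(\pi v)}
\]
are non-negative integers. Hence
\[
\sum_vz_v=w_0+\eta H_\eta(x,z'),\qquad\varphi=w_0+\eta H_\eta(\re x,r'),
\]
where $H_\eta$ is an entire function independent of $\nu$. As $\eta\to0$ it converges locally uniformly to
\[
H_0=\tfrac12x^2+\sum_bz'_b .
\]
For small $\eta$ the set $D=\{\sn\le1\}$ embeds in $Y$, and $\xi=O(\sqrt\eta)$ on it.

Let $g_0=|dx|^2+\sum r'_b|\langle d\zeta',b\rangle|^2$ be the metric defined by $H_0(\re x,r')$. The following estimates hold on $D$, uniformly for large $\nu$.
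\begin{enumerate}[label=(E\arabic*)]
\item A smooth function of $(x,z')$ has $g_0$-gradient bounded by a multiple of its $C^1$-norm. A smooth function of $(\re x,r')$ has Hessian in $(\re x,u')$ bounded, relative to $g_0$, by a multiple of its $C^2$-norm.
\item On the shell $\{1/4\le\sn\le1\}$, the $g_0$-gradient of $H_0$ is bounded below by a positive constant.
\end{enumerate}
Estimate (E1) follows from the chain rule. For (E2), use the vectors $m$ from the proof of Lemma~\ref{lem:deep} for $\Sigma'$. They have bounded length, and the derivatives of $H_0$ along them are $z'_b+O(1/\nu)$ for the generators $b$ of one cone. The remaining $z'_b$ are $O(1/\nu)$, and the derivative in $x$ is $x$.

\subsection*{Choice of parameters}

Pass to a sequence $\nu\to\infty$ along which the critical values of $\sum z_v$ converge. Let $\mathcal Z\subset\CC$ be the finite set of limits. We choose, in this order:
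\begin{itemize}
\item a small $\eps>0$;
\item a small $\alpha>0$ such that $\mathcal Z$ misses the open sector $\{0<\arg(w-w_0)<2\alpha\}$;
\item a small $\eta$;
\item a large $\nu$ from the sequence;
\item the neighbourhood of $W^\circ$.
\end{itemize}
The neighbourhood is taken so small that $\|W-W^\circ\|<1/\nu$ and the critical values of $W$ are within $1/\nu$ of those of $W^\circ$. Constants $C$ depend on none of these choices. The symbol $o(1)$ refers to $\nu\to\infty$.

\subsection*{Step 1: the potential $W'$}

Write $W=e^{-i\alpha}w_0+\eta H(x,z')$. On $\{|x|<2,\ |z'_b|<6\}$ the function $H$ is as close to $H_0$ as we wish. So $H(-,z')$ has a unique critical point $x^*(z')$ with $|x|\le1$, and this point is non-degenerate and small. Put
\[
W'(z')=H(x^*(z'),z').
\]
Then $W'-\sum z'_b$ is small and invariant. So $W'$ is a standard potential, and by \eqref{eq:def} it has an $\eps$-hyperbolic Hamiltonian $q'$.

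Call the set of critical points of $W$ in $D$ the \emph{cluster}. It is in equivariant bijection with the critical set of $W'$, and the bijection preserves non-degeneracy. It sends the level $\mu$ to
\[
\mu^\dagger=\im(e^{-i\alpha}w_0)+\eta\mu .
\]
Hence $W'$ is $\Gamma$-generic. By Lemmas~\ref{lem:dyn} and~\ref{lem:deep}, $\sn\le3\eps$ and $|H|\le4\eps$ on the cluster. The cluster is $\Gamma$-invariant and $W$ is $\Gamma$-generic, so no other critical point has a level $\mu^\dagger$.

\subsection*{Step 2: objects of $i_*\cC'$ have no components outside the cluster}

For $F\in\cC'$, the set $\ms(\widetilde{i_*F})$ lies in
\[
\Lambda^\dagger=\{(\theta,\xi):\theta\in T',\ (\theta,\pi\xi)\in\Lambda'\}.
\]
By Theorem~\ref{thm:SOD}(a), it is enough to show that for large $\nu$ every trapped trajectory starting on $\Lambda^\dagger$ stays in $D$. Suppose not. Take a sequence of counterexamples with $\nu\to\infty$, such that $r$ and $\xi$ converge at the starting points.

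By Lemma~\ref{lem:deep}, $\sum r_v\phi(\pi v)-\phi(\pi\xi)\to0$. So if $\lim r_v>0$, then $\pi v$ lies in the smallest cone of $\Sigma'$ containing $\lim\pi\xi$. By the definition of $\Lambda^\dagger$, we then have $\theta_v=0$ for large $\nu$. Thus $z_v-r_v\to0$ for all $v$, and the initial values of $e^{i\alpha}W$ converge to a real number $w\ge w_0$.

Along a trajectory $e^{i\alpha}W$ moves in the direction $e^{i\alpha}$, and its final values approach $\mathcal Z$. The open ray $w+e^{i\alpha}\RR_{>0}$ lies in the excluded sector. So the total increase of $\re W$, which equals $\int|\nabla\re W|^2ds$, tends to $0$.

On $K$, both $|\dot z_v|$ and $|\dot\xi|$ are at most $C|\nabla\re W|$. So during the first unit of time, $z$ and $\xi$ change by $o(1)$. During this time
\[
\dot\xi=\sum_v\re(e^{-i\alpha}z_v)\,v+o(1)=\cos\alpha\cdot\xi+o(1).
\]
Hence $\xi\to0$ at the starting points. Then $r_v\to0$ whenever $\pi v\ne0$, and so $d\varphi_0(u_0)\to0$. Since $x$ is real at these points, $\sn\to0$.

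The trajectories must therefore cross the shell $\{1/4\le\sn\le1\}$. By (E1) and (E2), this raises $\re W$ by a positive amount independent of $\nu$. This is a contradiction.

\subsection*{Step 3: deformation to a product}

Fix a smooth function $\beta(x,z')$ with values in $[0,1]$, equal to $1$ for $\sn\le1/4$ and to $0$ for $\sn\ge1/2$. We make two deformations, each with parameter $\lambda\in[0,1]$.

First replace $\varphi$ by
\[
\varphi+\lambda\eta\,\big(\beta\cdot(H_0-H_\eta)\big)(\re x,r').
\]
By (E1) this function has positive definite Hessian. Its differential gives a new identification $Y\cong T^*T$, and the flow of $\im W$ is again a gradient flow of $\re W$.

Next put
\[
H^\lambda=(1-\lambda)H+\lambda H_0+c_\lambda(z').
\]
Here the small holomorphic function $c_\lambda$ is chosen so that the critical value of $H^\lambda(-,z')$ is $W'(z')$. Thus $H^0=H$ and $H^1=\frac12x^2+W'$. Replace $H$ by $H+\beta\cdot(H^\lambda-H)$ on $D$. On the shell, (E1) and (E2) show that the real part still has positive derivative along the flow of the imaginary part. Elsewhere the function is holomorphic, and its critical values do not depend on $\lambda$.

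Both deformations change the Hamiltonian only where $\xi=O(\sqrt\eta)$, hence inside $\{h<1/10\}$. So it remains hyperbolic and gradient-like, with the same levels. By Theorem~\ref{thm:SOD}(c), the SOD is unchanged.

Write the final functions as $w_0+\eta\tilde\varphi$ and $e^{-i\alpha}w_0+\eta\tilde H$. Then $|\tilde H-e^{-i\alpha}H_\eta|\le\eps$ at all points of $K$ with $x$ real, and
\begin{equation}\label{eq:product}
\tilde\varphi=H_0(\re x,r'),\qquad\tilde H=\tfrac12x^2+W'(z')\qquad\text{on }\{\sn\le1/4\}.
\end{equation}

\subsection*{Step 4: the components in the cluster}

Let $F\in\cC'_\mu$. By Theorem~\ref{thm:SOD}(b), it has a representative $\cG'$ with two properties. First, $h'_-\le4\eps\max(\tau,h'_+)$ on $\MS(\cG')$. Second, $q'$ takes no level other than $\mu$ as a value on $\ms(\cG')\cap\{h'_+<1\}$.

Let $\cG$ be the direct image of $\cG'$ under $(\theta,t)\mapsto(i(\theta),\eta t)$. Then
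\[
\ms(\cG)=\{(\theta,\xi):\theta\in T',\ (\theta,\xi')\in\ms(\cG')\},\qquad\xi'=\pi\xi/\eta .
\]
Since $\eps$ is small, \eqref{eq:hh} shows that $\cG$ is a representative and that $\rho\circ i_*$ is a homotopy functor on $\Sh_{\Omega'_{4\eps}}(T')$. By Proposition~\ref{prop:rho},
\[
[\cG]=\rho\, i_*\cG'_\infty\cong\rho\, i_*\rho'\cG'_\infty\cong i_*F .
\]

We compute $\spec\cG$ for the deformed Hamiltonian. Consider a point of $\ms(\cG)\cap K$. There $x$ is real. Since $r_v<4$, both $u_0$ and $\eta r'$ are bounded by $C$. The formula for $z_v$ gives
\[
\xi'=\sum_b\kappa_br'_b\,b,\qquad C^{-1}\le\kappa_b=\partial\tilde\varphi/\partial r'_b\le C .
\]

Let $J\subset A'$ be a set that lies in no cone, and put $v_J=\sum_{b\in J}b$. Up to a factor independent of $\nu$, the product $\prod_{b\in J}r'_b$ equals
\[
e^{-\nu\left(\sum_{b\in J}\phi(b)-\phi(v_J)\right)}\prod_{b\in A'}(r'_b)^{\chi'_b(v_J)},
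\]
which is $o(1)$ by strict convexity. So $r'$ is supported on one cone up to $o(1)$, and $\chi'_b(\xi')=\kappa_br'_b+o(1)$.

The bound on $h'_-$ now gives $\sum r'_b(1-\cos\theta_b)\le C\eps\max(1,\sn)$. By the Cauchy--Schwarz inequality,
\[
\sum_b|z'_b-r'_b|\le C\sqrt\eps\,\max(1,\sn).
\]
In the same region $H_\eta(x,r')\ge\sn/C$ and $|\partial H_\eta/\partial z'_b|\le C$. Therefore
\[
\re\tilde H\ge\sn/C-C\sqrt\eps\,\max(1,\sn).
\]

If $\sn\ge1/4$, this exceeds $4\eps$, because $\eps$ is small. The trajectory of the point then cannot converge to the cluster.

If $\sn<1/4$, then \eqref{eq:product} gives $\kappa_b=1$. So $(\theta,\xi')$ is the point of $T^*T'$ corresponding to $\zeta'$, and $h'_+\le1/2+o(1)<1$ there. As $x$ is real, $\im\tilde H=q'(\theta,\xi')$. This is not a level of $W'$ other than $\mu$.

Thus $\spec\cG$ contains no level of the cluster other than $\mu^\dagger$. By Theorem~\ref{thm:SOD}(a) and Step 2, $i_*F\in\cC_{\mu^\dagger}$. \qed

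\begin{thebibliography}{BDFKK}

\bibitem[AB]{AB} A. Auel, M. Bernardara, \emph{Semiorthogonal decompositions and birational geometry of del Pezzo surfaces over arbitrary fields}, Proc. Lond. Math. Soc. 117 (2018).

\bibitem[AE]{AE} B. Antieau, E. Elmanto, \emph{Descent for semiorthogonal decompositions}, Adv. Math. 380 (2021).

\bibitem[BDFKK]{BDFKK} M. Ballard, C. Diemer, D. Favero, L. Katzarkov, G. Kerr, \emph{The Mori program and non-Fano toric homological mirror symmetry}, Trans. Amer. Math. Soc. 367 (2015).

\bibitem[BDM]{BDM} M. Ballard, A. Duncan, P. McFaddin, \emph{On derived categories of arithmetic toric varieties}, Ann. K-Theory 4 (2019).

\bibitem[BH]{BH} Q. Bai, Y. Hu, \emph{Toric mirror symmetry for homotopy theorists}, arXiv:2501.06649.

\bibitem[Bh]{Bh} B. Bhatt, \emph{Algebraization and Tannaka duality}, Camb. J. Math. 4 (2016).

\bibitem[BOR]{BOR} P. Belmans, S. Okawa, A. Ricolfi, \emph{Moduli spaces of semiorthogonal decompositions in families}, arXiv:2002.03303.

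\bibitem[Cox]{Cox} D. Cox, \emph{The homogeneous coordinate ring of a toric variety}, J. Algebraic Geom. 4 (1995).

\bibitem[Dem]{Dem} M. Demazure, \emph{Sous-groupes alg\'ebriques de rang maximum du groupe de Cremona}, Ann. Sci. \'Ec. Norm. Sup\'er. 3 (1970).

\bibitem[ESS]{ESS} A. Elagin, J. Schneider, E. Shinder, \emph{Atomic decompositions for derived categories of $G$-surfaces}, arXiv:2512.05064.

\bibitem[Fan]{Fan} \emph{Fan symmetries and exceptional collections on toric Fano varieties}, preprint, arXiv:2612.13018.

\bibitem[FLTZ]{FLTZ} B. Fang, C.-C. M. Liu, D. Treumann, E. Zaslow, \emph{A categorification of Morelli's theorem}, Invent. Math. 186 (2011).

\bibitem[FZ]{FZ} B. Fang, P. Zhou, \emph{Gamma II for toric varieties from integrals on T-dual branes and homological mirror symmetry}, arXiv:1903.05300.

\bibitem[GKS]{GKS} S. Guillermou, M. Kashiwara, P. Schapira, \emph{Sheaf quantization of Hamiltonian isotopies and applications to nondisplaceability problems}, Duke Math. J. 161 (2012).

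\bibitem[GQSX]{GQSX} T. Gui, C. Qin, K. Shen, R. Xiong, \emph{Permutation representations on cohomology of toric varieties}, arXiv:2609.06597.

\bibitem[GV]{GV} S. Guillermou, C. Viterbo, \emph{The singular support of sheaves is $\gamma$-coisotropic}, Geom. Funct. Anal. 34 (2024).

\bibitem[HL]{HL} D. Halpern-Leistner, \emph{The noncommutative minimal model program}, arXiv:2301.13168.

\bibitem[Ir]{Ir} H. Iritani, \emph{Global mirrors and discrepant transformations for toric Deligne--Mumford stacks}, SIGMA 16 (2020).

\bibitem[Kaw]{Kaw} Y. Kawamata, \emph{Derived categories of toric varieties}, Michigan Math. J. 54 (2006).

\bibitem[KKPY]{KKPY} L. Katzarkov, M. Kontsevich, T. Pantev, T. Y. Yu, \emph{Birational invariants from Hodge structures and quantum multiplication}, arXiv:2508.05105.

\bibitem[KN]{KN} B. Karpov, D. Nogin, \emph{Three-block exceptional collections over del Pezzo surfaces}, Izv. Math. 62 (1998).

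\bibitem[KS]{KS} M. Kashiwara, P. Schapira, \emph{Sheaves on manifolds}, Springer, 1990.

\bibitem[Kuw]{Kuw} T. Kuwagaki, \emph{The nonequivariant coherent-constructible correspondence for toric stacks}, Duke Math. J. 169 (2020).

\bibitem[Nor]{Nor} A. Nordskova, \emph{Disconnected $\mathrm{Stab}(X)$ and infinitely many braid group orbits}, arXiv:2607.25391.

\bibitem[NS]{NS} D. Nadler, V. Shende, \emph{Sheaf quantization in Weinstein symplectic manifolds}, arXiv:2007.10154.

\bibitem[Ok]{Ok} S. Okawa, \emph{Semi-orthogonal decomposability of the derived category of a curve}, Adv. Math. 228 (2011).

\bibitem[OY]{OY} G. Ouchi, T. Yoshida, \emph{Disconnectedness of stability manifolds and their geometric loci, and separation of braid orbits of semiorthogonal decompositions}, arXiv:2610.41344.

\bibitem[RS]{RS} M. Robalo, P. Schapira, \emph{A lemma for microlocal sheaf theory in the $\infty$-categorical setting}, Publ. RIMS 54 (2018).

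\bibitem[Tam]{Tam} D. Tamarkin, \emph{Microlocal condition for non-displaceability}, arXiv:0809.1584.

\bibitem[Tr]{Tr} D. Treumann, \emph{Remarks on the nonequivariant coherent-constructible correspondence for toric varieties}, arXiv:1006.5756.

\end{thebibliography}

\end{document}
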